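\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
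\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\title[The Gevrey smoothing conjecture for the Boltzmann equation]{The Gevrey smoothing conjecture for weak solutions of the homogeneous Boltzmann and Kac equations without cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak solutions of the homogeneous non-cutoff Boltzmann equation with finite mass, energy and entropy have been conjectured to lie in the Gevrey class $G^{1/(2\nu)}$ at all positive times, where $1+2\nu$ is the order of the angular singularity. For Maxwellian molecules we prove this for all $0<\nu<1$, in all dimensions, and for all measure data other than a Dirac mass. For hard potentials in three dimensions we show that the optimal Gevrey index is $\max\{1,1/(2\nu)\}$. Hence the conjecture is true there for $\nu\le\frac12$ and false for $\nu>\frac12$. We also show that it fails for soft potentials, even close to equilibrium.
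\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Grazing collisions make the Boltzmann operator coercive in $H^\nu$ \cite{ADVW}, so the natural model for the homogeneous equation is $\partial_tu+(-\Delta)^\nu u=0$. A solution of this model with a probability measure as initial datum satisfies
\[
|\hat u(t,\xi)|\le e^{-t|\xi|^{2\nu}} .
\]
\textsc{Barbaroux, Hundertmark, Ried} and \textsc{Vugalter} \cite{BHRV}, referring to \textsc{Desvillettes} and \textsc{Wennberg} \cite{DW}, formulated the corresponding expectation for the nonlinear equation.

\begin{conjecture*}[Gevrey smoothing]
If the angular singularity has order $1+2\nu$, then every weak solution with finite initial mass, energy and entropy lies in $G^{1/(2\nu)}$ for all $t>0$.
\end{conjecture*}

They proved it for Maxwellian molecules when $\nu\le\log(9/5)/\log2\approx0.848$. For larger $\nu$ their proof needs additional moments, whose order tends to infinity as $\nu\to1$. We remove this restriction, and we also decide the conjecture for kernels with a kinetic factor $|v-v_*|^\gamma$.

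\begin{theorem*}
For Maxwellian molecules $(\gamma=0)$ the conjecture holds for all $0<\nu<1$ and in every dimension $d\ge1$. In dimension three, for $\max\{-3,-\frac32-2\nu\}<\gamma\le1$, it holds if and only if
\[
\gamma=0,\qquad\text{or}\qquad\gamma>0\ \text{ and }\ \nu\le\tfrac12 .
\]
For $\gamma>0$ and $\nu>\frac12$, every weak solution becomes analytic, but there are solutions that do not become ultra-analytic.
\end{theorem*}

\begin{enumerate}
\item The precise statements and the hypotheses on the angular kernel are in Theorems \ref{thm:I}, \ref{thm:II} and \ref{thm:III}.
\item Inverse power law forces have $\gamma=1-4\nu$, and all of them are covered. For these, the conjecture holds exactly for hard potentials and Maxwellian molecules.
\end{enumerate}

\subsection{The non-cutoff Boltzmann and Kac models}
We consider
\begin{equation}\label{eq:B}
\partial_tf=Q(f,f),\qquad f(0)=f_0\ge0,
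\end{equation}
where, for $d\ge2$,
\[
Q(g,f)(v)=\int_{\R^d}\int_{\Sp^{d-1}}B\,\big(g(v_*')f(v')-g(v_*)f(v)\big)\dd\sigma\dd v_*,\qquad B=|v-v_*|^\gamma b(\cos\theta).
\]
Here $v'$ and $v_*'$ are $\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The function $b\ge0$ is supported in $0\le\theta\le\pi/2$. For some $\kappa>0$ and $0<\nu<1$ it satisfies
\begin{equation}\label{eq:sing}
\sin^{d-2}\theta\,b(\cos\theta)\sim\kappa\theta^{-1-2\nu}\quad(\theta\to0),\qquad\int_0^{\pi/2}\sin^d\theta\,b(\cos\theta)\dd\theta<\infty .
\end{equation}
In Theorems \ref{thm:II} and \ref{thm:III} we take $d=3$ and also make the usual assumption
\begin{equation}\label{eq:two}
C^{-1}\le\theta^{1+2\nu}\sin\theta\,b(\cos\theta)\le C\qquad(0<\theta\le\pi/2).
\end{equation}
For $d=1$, $Q$ is the Kac operator, with $\gamma=0$ and $v'=v\cos\theta-v_*\sin\theta$. Its kernel $b_1\ge0$ is an even function on $[-\frac\pi2,\frac\pi2]$ with
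\begin{equation}\label{eq:kac}
b_1(\theta)\sim\kappa|\theta|^{-1-2\nu}\quad(\theta\to0),\qquad\int b_1(\theta)\sin^2\theta\dd\theta<\infty .
\end{equation}
Singular angular integrals are limits of the integrals over $|\theta|>\eps$. We write $\jp v=(1+|v|^2)^{1/2}$, $\|f\|_{L^1_k}=\int\jp v^k|f|\dd v$ and $\hat f(\xi)=\int e^{-iv\cdot\xi}f\dd v$. A prime on a function denotes evaluation at $v'$.

\begin{definition}\label{def:weak}
A \emph{weak solution} on a time interval is a function $f\ge0$ that is continuous in time as a distribution, is bounded in $L^1_2\cap L\log L$, and satisfies \eqref{eq:B} when tested against $C_c^\infty$ functions. Its mass is conserved, and its energy and $\int f\log f$ do not exceed their initial values. For $\gamma\ne0$ we require, as in \cite{Vil,AMUXYb}, that momentum and energy are conserved and that $\|f(t)\|_{L^1_{2+\max\{\gamma,0\}}}$ is locally integrable in time.
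\end{definition}

For existence see \cite{Ark,Des,Vil}. Replacing $f$ by $cf(ct,v)$, we may normalise the mass to one when convenient.

If $\gamma=0$, Bobylev's identity \cite{Bob} turns \eqref{eq:B} into an equation for $\phi=\hat f$:
\begin{equation}\label{eq:bob}
\partial_t\phi(t,\xi)=\int\big[\phi(t,\xi^+)\phi(t,\xi^-)-\phi(t,\xi)\big]\dd\fb .
\end{equation}
For $d\ge2$ we have $\xi^\pm=\frac12(\xi\pm|\xi|\sigma)$ and $\mathrm d\fb=b(\cos\theta)\dd\sigma$, where $\theta$ is now measured from $\xi$. For $d=1$ we have $\xi^+=\xi\cos\theta$, $\xi^-=\xi\sin\theta$ and $\mathrm d\fb=b_1\dd\theta$.

\begin{definition}
Let $\gamma=0$. A \emph{measure solution} is a weakly continuous family $(f(t))_{t\ge0}$ of probability measures such that, for each $\xi$, the function $\phi(\cdot,\xi)$ is $C^1$ and satisfies \eqref{eq:bob}.
\end{definition}

No moment is required. Every weak solution of mass one is a measure solution. Indeed, the energy bound allows $e^{-iv\cdot\xi}$ as a test function. It also makes the integrand of \eqref{eq:bob} uniformly $O(\theta^2)$ after averaging over the azimuth (over $\pm\theta$ if $d=1$), so the right-hand side is continuous in $t$.

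\subsection{Higher regularity of weak solutions}

\begin{definition}
For $p>0$, $f$ belongs to the Gevrey class $G^{1/p}$ if $e^{\eps|D|^p}f\in L^2$ for some $\eps>0$. Equivalently, $\|\partial_j^nf\|_{L^2}\le C^{n+1}(n!)^{1/p}$ for all $n$ and all coordinate directions $j$. Such a function is analytic if $p=1$ and ultra-analytic if $p>1$.
\end{definition}

For Maxwellian molecules, \textsc{Desvillettes, Furioli} and \textsc{Terraneo} \cite{DFT} proved that Gevrey regularity propagates. \textsc{Morimoto} and \textsc{Yang} \cite{MY} obtained $H^\infty$ smoothing for measure data other than a Dirac mass, and \textsc{Glangetas, Li} and \textsc{Xu} \cite{GLX} obtained the index $1/(2\nu)$ near equilibrium. To our knowledge, \cite{BHRV} is the best previous result for general data.

For hard potentials, weak solutions are known to become Schwartz functions \cite{AMUXYb}. The Gevrey estimates we know of require strong decay, as in \textsc{Morimoto} and \textsc{Ukai} \cite{MU} and \textsc{Zhang} and \textsc{Yin} \cite{ZY}, or closeness to equilibrium. In the latter setting \textsc{Chen, Li} and \textsc{Xu} \cite{CLX} reached the index $\max\{1,1/(2\nu)\}$, also for the inhomogeneous equation. From toy models they predicted that it is optimal.

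For soft potentials with $\gamma+2\nu<0$, \textsc{He} and \textsc{Ji} \cite{HJ} showed that slowly decaying data can prevent even $H^\infty$ smoothing. For soft potentials and data with Gaussian decay, \textsc{He, Ji} and \textsc{Li} \cite{HJL} obtained the index $\max\{1,(2-\gamma)/(4\nu)\}$ and suggested that it is sharp.

\begin{theorem}[Gevrey smoothing I: Maxwellian molecules]\label{thm:I}
Let $\gamma=0$, $d\ge1$ and $0<\nu<1$, and assume \eqref{eq:sing}, or \eqref{eq:kac} if $d=1$.
\begin{enumerate}[label=(\roman*)]
\item Let $f$ be a measure solution whose initial datum is not carried by an affine hyperplane. Then there is $\beta>0$ such that
\begin{equation}\label{eq:main}
|\hat f(t,\xi)|\le\exp\big(-\beta\min\{|\xi|^2,\,t|\xi|^{2\nu}\}\big)\qquad\text{for all }t\ge0,\ \xi\in\R^d .
\end{equation}
\item Let $f$ be a measure solution whose initial datum is not a Dirac mass. Then $f(t)\in G^{1/(2\nu)}$ for all $t>0$.
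\item There are $K<\infty$ and a weak solution, with a bounded and exponentially decaying initial datum, such that $\hat f(t,\xi)\ge\jp\xi^{-2d}e^{-Kt|\xi|^{2\nu}}$ for all $t$ and $\xi$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Gevrey smoothing II: hard potentials]\label{thm:II}
Let $d=3$, $0<\gamma\le1$ and $0<\nu<1$, and assume \eqref{eq:sing} and \eqref{eq:two}. Then every weak solution satisfies $f(t)\in G^{\max\{1,1/(2\nu)\}}$ for all $t>0$.
\end{theorem}

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and set
\begin{equation}\label{eq:p}
p=p(\gamma,\nu)=\begin{cases}\min\{2\nu,1\},&\gamma>0,\\ 4\nu/(2-\gamma),&\gamma\le0.\end{cases}
\end{equation}

\begin{theorem}[Limits of Gevrey smoothing]\label{thm:III}
Let $d=3$, $0<\nu<1$ and $\max\{-3,-\frac32-2\nu\}<\gamma\le1$, and assume \eqref{eq:sing} and \eqref{eq:two}. For all $T,\eta>0$ there are $Y<\infty$ and a weak solution $f$ on $[0,T]$ such that
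\[
\int_{\R^3}\frac{(f_0-M)^2}{M}\dd v\le\eta\qquad\text{and}\qquad e^{Y|D|^p}f(T)\notin L^2 .
\]
In particular, $f(T)\notin G^{1/q}$ for every $q>p$.
\end{theorem}

Since $p<2\nu$ when $\gamma<0$, and also when $\gamma>0$ and $\nu>\frac12$, these three results give the theorem stated at the beginning.

\begin{remarks}
\begin{enumerate}[label=(\roman*)]
\item Both terms in \eqref{eq:main} have the right order. For the first this is shown by Maxwellian equilibria, and for the second by Theorem \ref{thm:I}(iii). For $d\ge2$, Dirac masses are stationary, so they must be excluded.
\item For weak solutions of mass one, $\beta$ depends only on the kernel, the dimension and bounds for the initial energy and entropy. This follows from the proof and from the bound $1-|\hat f_0(\xi)|\ge c\min\{1,|\xi|^2\}$ of \cite{ADVW}.
\item For soft potentials we only disprove the conjecture. We do not determine the optimal regularity for general data of finite energy.
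\end{enumerate}
\end{remarks}

The proofs rest on three separate arguments.
\begin{enumerate}[label=(\arabic*)]
\item For $\gamma=0$ we apply a maximum principle to $|\hat f|$. This avoids the passage from $L^2$ bounds to pointwise bounds, which is where moments enter in \cite{BHRV}. The compatibility of subadditive weights with \eqref{eq:bob} underlies the propagation results of \cite{Bob,CGT,DFT}. Here we let the weight grow in time and pay for the growth with the coercivity at low frequencies.
\item For $\gamma>0$ we use Leibniz' rule and induction on the order of the derivative, as in \cite{MU,CLX}, but with one fixed polynomial weight. The estimates needed are variants of those of \textsc{He} \cite{He} and of \textsc{Alonso, Morimoto, Sun} and \textsc{Yang} \cite{AMSY}, and we prove them directly.
\item For Theorem \ref{thm:III}, holomorphic dependence on the datum transfers any smoothing property to the linearised semigroup, which we test with wave packets. If $\gamma>0$ and $\nu>\frac12$, we show instead that some radial eigenfunctions have a finite radius of analyticity.
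\end{enumerate}

\section{Gevrey regularity and (ultra-)analyticity for Maxwellian molecules}

Let $f$ be a measure solution. Then $\phi=\hat f$ is jointly continuous and $|\phi|\le1$. Put $s=|\xi|^2$, and put $x=\sin^2(\theta/2)$ if $d\ge2$ and $x=\sin^2\theta$ if $d=1$. Then $|\xi^-|^2=xs$ and $|\xi^+|^2=(1-x)s$. The assumptions on the kernel give, for $a>\nu$ and $\rho>0$,
\begin{equation}\label{eq:ang}
\int x^a\dd\fb<\infty,\qquad\int\min\{1,xs\}\dd\fb\le Cs^\nu,\qquad\int_{xs\le\rho^2}xs\dd\fb\ge c_\rho s^\nu\quad(s\ge\rho^2).
\end{equation}

\subsection{The contact inequality and low frequencies}
Let $w>0$ be a function of $(t,s)$ with a left time derivative $\partial_t^-w$. Suppose that $|\phi(t,\xi)|\le w(t,s)$ for $t\le t_1$, with equality at $t_1>0$. Since $\partial_t|\phi|=\re(\bar\phi\,\partial_t\phi)/|\phi|$, equation \eqref{eq:bob} gives, at $(t_1,\xi)$,
\begin{equation}\label{eq:contact}
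\frac{\partial_t^-w}{w}\le\frac{\partial_t|\phi|}{|\phi|}\le\liminf_{\eps\to0}\int_{|\theta|>\eps}\Big(\frac{|\phi(\xi^+)|\,|\phi(\xi^-)|}{w(s)}-1\Big)\dd\fb .
\end{equation}

\begin{lemma}\label{lem:low}
If $f_0$ is not carried by an affine hyperplane, there are $c_0,\rho>0$ such that $|\phi(t,\xi)|\le e^{-c_0|\xi|^2}$ for all $t\ge0$ and $|\xi|\le\rho$.
\end{lemma}

\begin{proof}
For $|\xi|\le\rho$ we have
\[
1-|\phi(0,\xi)|^2=\iint\big(1-\cos\xi\cdot(v-v_*)\big)f_0(\mathrm dv)f_0(\mathrm dv_*)\ge\frac13\iint_{|v-v_*|\le1/\rho}\big(\xi\cdot(v-v_*)\big)^2f_0(\mathrm dv)f_0(\mathrm dv_*).
\]
The last quadratic form is positive definite if $\rho$ is small. This proves the bound at $t=0$.

To propagate it, we add a small power of $|\xi|$ to the exponent, in the spirit of the Fourier distances of \cite{TV,CK}. Fix $a\in(\nu,1)$, $K>2\int x^a\dd\fb$ and $T>0$. For $\eps>0$ with $\eps e^{KT}\rho^{2a}\le1$, set
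\[
w(t,s)=\exp\big(-c_0s+\eps e^{Kt}s^a\big).
\]
Consider the set of $(t,\xi)$ with $t\le T$, $0<|\xi|\le\rho$ and $|\phi|\ge w$. It is compact, because $w>1$ for small $s>0$, and it contains no point with $t=0$. If it is not empty, take a point of it with the least time $t$. At that time $|\phi|\le w$ on the ball of radius $\rho$, which contains $\xi^\pm$. Therefore
\[
\frac{|\phi(\xi^+)||\phi(\xi^-)|}{w(s)}\le\exp\Big(\eps e^{Kt}s^a\big(x^a+(1-x)^a-1\big)\Big)\le1+2\eps e^{Kt}s^ax^a .
\]
Then \eqref{eq:contact} gives $K\le2\int x^a\dd\fb$, a contradiction. Hence $|\phi|\le w$, and we let $\eps\to0$.
\end{proof}

\subsection{Gevrey smoothing of measure solutions}

\begin{proof}[Proof of Theorem \ref{thm:I}(i)]
Take $c_0$ and $\rho$ from Lemma \ref{lem:low}. By \eqref{eq:ang} there is $c_1>0$ with
\[
\int_{xs\le\rho^2}\big(1-e^{-c_0xs/2}\big)\dd\fb\ge c_1s^\nu\qquad(s\ge\rho^2).
\]
Fix $0<\beta<\min\{c_0/2,c_1\}$. For $\eps>0$ let
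\[
\psi(t,s)=\beta\min\{s,(t-\eps)s^\nu\},\qquad w=e^{-\psi}.
\]
Lemma \ref{lem:low} gives $|\phi|\le w$ for $s\le\rho^2$. Moreover, $w>1$ when $t<\eps$ and $s>0$.

Suppose that $|\phi|\ge w$ at some time and some point of an annulus $\rho\le|\xi|\le R$. Let $t_1\ge\eps$ be the first such time, and let $\xi$ be a point of contact. At time $t_1$ we have $|\phi|\le w$ on the whole ball of radius $R$. The function $\psi(t_1,\cdot)$ is concave and vanishes at $0$, so it is subadditive. Consequently
\[
\frac{|\phi(\xi^+)||\phi(\xi^-)|}{w(s)}\le e^{\psi(s)-\psi((1-x)s)}|\phi(\xi^-)|\le e^{\psi(xs)}|\phi(\xi^-)| .
\]
The right-hand side is at most $1$ for every angle. If $xs\le\rho^2$, Lemma \ref{lem:low} bounds it by $e^{(\beta-c_0)xs}\le e^{-c_0xs/2}$. Thus \eqref{eq:contact} yields
\[
-\beta s^\nu\le-\partial_t^-\psi\le-c_1s^\nu,
\]
which contradicts the choice of $\beta$. So $|\phi|\le w$ everywhere, and $\eps\to0$ gives \eqref{eq:main}.
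\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}(ii)]
For $d=1$ a hyperplane is a point, and (i) applies. Let $d\ge2$. By continuity, $f(t_1)$ is not a Dirac mass for small $t_1>0$. We show that it is not carried by a hyperplane either. Then (i), applied from time $t_1$, proves the claim.

Suppose that $f(t_1)$ is carried by a hyperplane with unit normal $e$. Then $|\phi(t_1,re)|=1$ for all $r>0$. By \eqref{eq:contact} with $w=1$, it follows that $|\phi(t_1,(re)^-)|=1$ for $\fb$-almost every $\sigma$, and by continuity for all $\sigma$ near $e$. As $r$ and $\sigma$ vary, the points $(re)^-$ fill a set with non-empty interior. The set on which a characteristic function has modulus one is an additive group, so $|\phi(t_1,\cdot)|\equiv1$. Thus $f(t_1)$ is a Dirac mass, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}(iii)]
Let $\hat f_0=\jp\xi^{-2d}$. This Bessel kernel is positive, bounded, even and exponentially decaying. The construction by cutoff approximation \cite{Ark,Des} gives an even weak solution. Its Fourier transform is real, and $\phi(t,\xi)\ge1-C_1|\xi|^2$ by the energy bound.

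Put $w=(1-\eps)(1+s)^{-d}e^{-Kts^\nu}$. Suppose that $\phi$ first touches $w$ from above, within a closed ball centred at the origin, at $(t,\xi)$. Then $t>0$ and $\xi\ne0$. Since $w$ is positive and decreasing in $s$, we have $\phi(\xi^+)\ge w(s)$ and $\phi(\xi^-)\ge(1-C_1xs)_+$. Hence
\[
-Ks^\nu w\ge\partial_t\phi\ge-w\int\min\{1,C_1xs\}\dd\fb\ge-Cs^\nu w .
\]
This is impossible if $K>C$. Let $\eps\to0$.
\end{proof}

\section{Gevrey regularity and analyticity for hard potentials}

In this section the hypotheses of Theorem \ref{thm:II} are in force. Our starting point is the following known result. It combines the production of moments \cite{Wen} with \cite[Theorem 1.1]{AMUXYb}; see the discussion after that theorem.

\begin{proposition}\label{prop:S}
Every weak solution belongs to $L^\infty([t_0,t_1];\cS(\R^3))$ for all $0<t_0<t_1$.
\end{proposition}

Accordingly, all functions in this section are real Schwartz functions. We write $w$ for $v_*$ and $\|\cdot\|$ for the $L^2$ norm.

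\subsection{Coercivity and an upper bound in the same norm}
For $w\in\R^3$ and $a\in\{0,\gamma\}$ define
\[
\cE^a_w(h)=\iint|v-w|^ab\,(h'-h)^2\dd\sigma\dd v,\qquad q_w(h,k)=\iint|v-w|^\gamma b\,h\,(k'-k)\dd\sigma\dd v .
\]
Then $\jp{Q(g,h),k}=\int g(w)q_w(h,k)\dd w$.

The vector $v'-w$ has length $|v-w|\cos\frac\theta2$ and makes the angle $\frac\theta2$ with $v-w$. The vector $v'-v$ has length $|v-w|\sin\frac\theta2$ and makes the angle $\frac{\pi-\theta}2$ with $w-v$. So, if a bar denotes the mean over the azimuth at fixed $\theta$,
\begin{equation}\label{eq:change}
\int\overline{F(v')}\dd v=\cos^{-3}\tfrac\theta2\int F,\qquad\int\overline{F(v')}\dd w=\sin^{-3}\tfrac\theta2\int F .
\end{equation}
The first identity gives the cancellation formula of \cite{ADVW},
\begin{equation}\label{eq:cancel}
q_w(h,h)=-\tfrac12\cE^\gamma_w(h)+C_\gamma\int|v-w|^\gamma h^2\dd v .
\end{equation}
With $H=\jp v^{\gamma/2}h$, we use the norm
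\[
\tn h^2=\cE^0_0(H)+\|H\|_{H^\nu}^2 .
\]

\begin{lemma}\label{lem:forms}
\begin{enumerate}[label=(\roman*)]
\item $\cE_w^\gamma(h)\le C\jp w^3\tn h^2$.
\item $|q_w(h,k)|\le C\jp w^3\tn h\,\tn k$.
\item If $f\ge0$ has mass one, then $\jp{Q(f,h),h}\le-c\tn h^2+C\|H\|^2$. Here $c,C>0$ are uniform for $f$ in bounded subsets of $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|v'-v|\le C\theta\jp{v'}\jp w$, and therefore
\begin{equation}\label{eq:hH}
\big|\jp v^{\gamma/2}(h'-h)-(H'-H)\big|\le C\theta\jp w|H'| .
\end{equation}
Bobylev's identity for $Q(\delta_w,H)$ with $\gamma=0$, together with \eqref{eq:change}, gives
\[
\cE_w^0(H)=(2\pi)^{-3}\iint b\,\big|\hat H(\xi)-e^{-iw\cdot\xi^-}\hat H(\xi^+)\big|^2\dd\sigma\dd\xi .
\]
Since $|\xi^-|\le\theta|\xi^+|$, the triangle inequality and \eqref{eq:change} show that
\begin{equation}\label{eq:shift}
\big|\cE_w^0(H)^{1/2}-\cE^0_0(H)^{1/2}\big|^2\le C\iint b\min\{1,\theta^2|w|^2|\xi|^2\}|\hat H(\xi)|^2\dd\sigma\dd\xi\le C|w|^{2\nu}\|H\|^2_{H^\nu}.
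\end{equation}
Now (i) follows from \eqref{eq:hH}, \eqref{eq:shift} and $|v-w|^\gamma\le C\jp w\jp v^\gamma$.

(ii) By (i) it suffices to prove
\begin{equation}\label{eq:sector}
|q_w(h,k)|^2\le C\big(\cE^\gamma_w(h)+\||v-w|^{\gamma/2}h\|^2\big)\big(\cE^\gamma_w(k)+\||v-w|^{\gamma/2}k\|^2\big).
\end{equation}
By translation we may take $w=0$. Regard $q_0$ as a form in $|v|^{\gamma/2}h$ and $|v|^{\gamma/2}k$. At fixed $\theta$, the map $F\mapsto\overline{F(v')}$ is a dilation by $c_\theta=\cos\frac\theta2$ composed with an average over circles on the sphere. So spherical harmonics and the unitary Mellin transform in $|v|$ diagonalise $q_0$. The multiplier is
\[
m(\ell,\tau)=\int b\,\big(c_\theta^{\,i\tau-(3+\gamma)/2}P_\ell(c_\theta)-1\big)\dd\sigma=\int b\,\big(c_\theta^{\,i\tau}P_\ell(c_\theta)-1\big)\dd\sigma+O(1),
\]
where $P_\ell$ is the Legendre polynomial. As $|P_\ell|\le1$ and $|\log c_\theta|\asymp\theta^2$,
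\[
|\im m|\le C|\tau|^\nu+C,\qquad-\re m\ge\int b\,\big(1-|\cos(\tau\log c_\theta)|\big)\dd\sigma-C\ge c|\tau|^\nu-C .
\]
Hence $|m|\le C(C_1-\re m)$ for some constant $C_1$. The multipliers truncated to $\theta>\eps$ obey the same upper bound, and their real parts converge monotonically up to a bounded term; this justifies the representation of $q_0$. The Cauchy--Schwarz inequality and \eqref{eq:cancel} now give \eqref{eq:sector}.

(iii) Choose $R$ so that $f_R=f\mathbf 1_{|w|\le R}$ has mass at least $\frac12$. The coercivity estimate of \cite{ADVW} states that $\int f_R\,\cE_w^0(H)\dd w\ge c\|H\|_{H^\nu}^2-C\|H\|^2$. With \eqref{eq:shift} it gives
\begin{equation}\label{eq:coer0}
\int f_R(w)\,\cE_w^0(H)\dd w\ge c\tn h^2-C\|H\|^2 .
\end{equation}
To estimate the part of the left-hand side where $|v-w|<\eps$, bound $f_R$ by $\|f\|_\infty$, use $u=v-w$ and $v$ as variables, and apply Plancherel's theorem in $v$. This part is then at most
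\[
C\|f\|_\infty\int_{|u|<\eps}\iint b\min\{1,\theta^2|u|^2|\xi|^2\}|\hat H(\xi)|^2\dd\sigma\dd\xi\dd u\le C\eps^3\|H\|_{H^\nu}^2 .
\]
For a small fixed $\eps$, therefore, \eqref{eq:coer0} remains true when the integral is restricted to $|v-w|\ge\eps$. In that region $|v-w|^\gamma\ge c\jp v^\gamma$ for $|w|\le R$. So \eqref{eq:hH} gives $\int f\,\cE_w^\gamma(h)\dd w\ge c\tn h^2-C\|H\|^2$, and \eqref{eq:cancel} completes the proof.
\end{proof}

\subsection{The commutator with a polynomial weight}
Let $W=\jp v^5$, and put
\[
(h,k)_\sX=\jp{Wh,Wk},\qquad\|h\|_\sY=\tn{Wh},\qquad\|h\|_\sZ=\|\jp v^{\gamma/2}Wh\| .
\]
Then $\|h\|_{L^1_3}\le C\|h\|_\sX$ and $\|h\|_\sX\le\|h\|_\sZ\le\|h\|_\sY$.

\begin{proposition}\label{prop:weighted}
For $f$ as in Lemma \ref{lem:forms}(iii),
\begin{align}
|(Q(g,h),k)_\sX|&\le C\big(\|g\|_\sX\|h\|_\sY+\|g\|_\sZ\|h\|_\sX\big)\|k\|_\sY,\label{eq:tri}\\
(Q(f,h),h)_\sX&\le-c\|h\|_\sY^2+C\|h\|_\sZ^2 .\label{eq:coer}
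\end{align}
\end{proposition}

\begin{proof}
With $K=Wk$ we have $(Q(g,h),k)_\sX=\jp{Q(g,Wh),K}+\mathcal R$, where
\[
\mathcal R=\iiint B\,g(w)h(v)(W'-W)K'\dd\sigma\dd v\dd w .
\]
By Lemma \ref{lem:forms}, both assertions follow from
\begin{equation}\label{eq:R}
|\mathcal R|\le C\|g\|_{L^1_3}\|h\|_\sZ\|k\|_\sY+C\|g\|_\sZ\|h\|_{L^1_1}\|k\|_\sZ .
\end{equation}

Consider first the region $|v'-v|\le\jp v/2$. This condition does not involve the azimuth, and $\overline{v'-v}=-\sin^2\frac\theta2\,(v-w)$. So Taylor's formula gives
\[
|W'-W|\le C\theta\jp wW,\qquad|\overline{W'-W}|\le C\theta^2\jp w^2W .
\]
Write $K'=(K'-K)+K$. For the first term use the first bound, the Cauchy--Schwarz inequality and Lemma \ref{lem:forms}(i). For the second term use the second bound. Both contributions are at most $C\|g\|_{L^1_3}\|h\|_\sZ\|k\|_\sY$.

In the remaining region,
\[
|W'-W|\le C|v'-v|^5\le C\theta^5\big(W(v)+W(w)\big).
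\]
For the term with $W(v)$, use $|v-w|^\gamma\le C\jp w\jp v^{\gamma/2}\jp{v'}^{\gamma/2}$, the Cauchy--Schwarz inequality in $v$, and the first identity in \eqref{eq:change}. This gives $C\|g\|_{L^1_1}\|h\|_\sZ\|k\|_\sZ$.

For the term with $W(w)$, use $|v-w|^\gamma\le C\theta^{-1/2}\jp v\jp w^{\gamma/2}\jp{v'}^{\gamma/2}$, the Cauchy--Schwarz inequality in $w$, and the second identity in \eqref{eq:change}. This gives $C\|g\|_\sZ\|h\|_{L^1_1}\|k\|_\sZ\int b\,\theta^3\dd\sigma$, and \eqref{eq:R} follows.
\end{proof}

\subsection{Gevrey smoothing of weak solutions}
Let $\partial$ be a coordinate derivative. For $\Lambda\ge1$ and $0<\eps\le1$ we have
\begin{equation}\label{eq:interp}
\Lambda\|\partial h\|_\sZ^2\le\eps\|\partial h\|_\sY^2+C_\eps\Lambda^{1/\nu}\|h\|_\sY^2 .
\end{equation}
To see this, put $\widetilde W=\jp v^{\gamma/2}W$ and split $\widetilde W\partial h$ at the frequency $r=(\Lambda/\eps)^{1/(2\nu)}$. The high-frequency part has norm at most $r^{-\nu}\|\partial h\|_\sY$. Since $\widetilde W\partial h=\partial(\widetilde Wh)-(\partial\widetilde W)h$, the low-frequency part has norm at most $Cr^{1-\nu}\|h\|_\sY$.

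\begin{proof}[Proof of Theorem \ref{thm:II}]
Move the origin of time to an arbitrary $t_0>0$. By Proposition \ref{prop:S} and the equation, $f$ is then Lipschitz on $[0,1]$ with values in $\cS$. Set
\[
h_n=t^{n/(2\nu)}\partial^nf,\qquad E_n^2=\sup_{0\le t\le1}\|h_n\|_\sX^2+\int_0^1\|h_n\|_\sY^2\dd t<\infty .
\]
Since $Q$ commutes with translations, Leibniz' rule gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|h_n\|_\sX^2=\frac n{2\nu t}\|h_n\|_\sX^2+\sum_{j=0}^n\binom nj\big(Q(h_j,h_{n-j}),h_n\big)_\sX .
\]
Let $n\ge1$. Apply \eqref{eq:coer} to the term $j=0$ and \eqref{eq:tri} to the other terms. The term $j=n$ is at most $C\|h_n\|_\sZ\|h_n\|_\sY$. By Young's inequality,
\begin{multline*}
\frac{\mathrm d}{\mathrm dt}\|h_n\|_\sX^2+c\|h_n\|_\sY^2\le\frac{Cn}t\|h_n\|_\sZ^2\\+C\sum_{j=1}^{n-1}\binom nj\big(\|h_j\|_\sX\|h_{n-j}\|_\sY+\|h_j\|_\sY\|h_{n-j}\|_\sX\big)\|h_n\|_\sY,
\end{multline*}
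with constants independent of $n$. As $h_n=t^{1/(2\nu)}\partial h_{n-1}$, \eqref{eq:interp} bounds the first term on the right by $\frac c2\|h_n\|_\sY^2+Cn^{1/\nu}\|h_{n-1}\|_\sY^2$. We integrate in time, using $h_n(0)=0$, and obtain
\[
E_n\le Cn^{1/(2\nu)}E_{n-1}+C\sum_{j=1}^{n-1}\binom njE_jE_{n-j}.
\]
Let $p=\min\{2\nu,1\}$ and $a_n=E_n/(n!)^{1/p}$. Since $1/p\ge\max\{1,1/(2\nu)\}$,
\[
a_n\le Ca_{n-1}+C\sum_{j=1}^{n-1}a_ja_{n-j}.
\]
The equation $\alpha=Cz(a_0+\alpha)+C\alpha^2$ has a solution $\alpha(z)$ that is analytic near $0$ and vanishes there. For $n\ge1$ its Taylor coefficients dominate the $a_n$. Hence $a_n\le C^{n+1}$, that is,
\[
\|\partial^nf(t)\|_\sX\le C^{n+1}t^{-n/(2\nu)}(n!)^{1/p}\qquad(0<t\le1).\qedhere
\]
\end{proof}

\section{Limits of Gevrey smoothing}

We now assume the hypotheses of Theorem \ref{thm:III}, with $p$ given by \eqref{eq:p}. Note that $p<2$. We write $e=(1,0,0)$, and $\zeta_\perp$ for the component of $\zeta$ orthogonal to $e$.

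\subsection{Reduction to the linearised equation}
In this section and in Appendix \ref{app:A}, $\|\cdot\|$ and $\jp{\cdot,\cdot}$ refer to $\cH=L^2(M\dd v)$. Define
\[
\Gamma(a,h)=M^{-1}Q(Ma,Mh),\qquad\cL h=-\Gamma(1,h)-\Gamma(h,1),
\]
and
\[
\cD(h)=-\jp{\Gamma(1,h),h}=\frac12\iiint B\,M(v)M(v_*)|h'-h|^2\dd\sigma\dd v\dd v_* .
\]
Let $\cV$ be the completion of $C_c^\infty$ in the norm $\|h\|_\cV^2=\|h\|^2+\cD(h)$. We use the following estimates from the theory near equilibrium; see \cite[Section 2]{GS}, \cite{AMUXYa} and \cite{DLSS}.\footnote{These papers state them for $g=\sqrt Mh$ and for an anisotropic norm $|g|_N$. Their coercivity and trilinear estimates, applied to $\cD(h)=\jp{\cL h,h}+\jp{\Gamma(h,1),h}$, show that $\|h\|_\cV\asymp|g|_N+\|g\|_{L^2}$.} The operator $\cL$ is non-negative and self-adjoint with form domain $\cV$, and, with $g=\sqrt Mh$,
\begin{gather}
\jp{\cL h,h}+\|h\|^2\asymp\|h\|_\cV^2,\qquad|\jp{\Gamma(a,h),k}|\le C\|a\|\,\|h\|_\cV\|k\|_\cV,\label{eq:GS1}\\
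c\big(\|\jp v^{\gamma/2}g\|_{H^\nu}+\|\jp v^{\nu+\gamma/2}g\|_{L^2}\big)\le\|h\|_\cV\le C\|\jp v^2g\|_{H^\nu}.\label{eq:GS2}
\end{gather}
The next lemma is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:family}
Let $T>0$ and $h_0\in\cH$. There is $\eps_0>0$ such that, for complex $|\eps|<\eps_0$, the problem
\[
\partial_th+\cL h=\Gamma(h,h),\qquad h(0)=\eps h_0,
\]
has a solution $h^\eps$ of norm $O(|\eps|)$ in $C([0,T];\cH)\cap L^2(0,T;\cV)$. The map $\eps\mapsto h^\eps(T)$ is holomorphic, with derivative $e^{-T\cL}h_0$ at $0$. If $h_0\ge0$ and $0\le\eps<\eps_0$, then $f^\eps=M(1+h^\eps)$ is a weak solution of \eqref{eq:B} on $[0,T]$.
\end{lemma}

\begin{proposition}\label{prop:lin}
Suppose that the conclusion of Theorem \ref{thm:III} fails for some $T$ and $\eta$. Then for every $Y>0$ there is $C_Y$ such that
\begin{equation}\label{eq:lin}
\big|\big(Me^{-T\cL}h_0\big)^{\wedge}(\xi)\big|\le C_Y\|h_0\|\,e^{-Y|\xi|^p}\qquad(h_0\in\cH,\ \xi\in\R^3).
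\end{equation}
\end{proposition}

\begin{proof}
Let $h_0\ge0$. There is $0<\eps_1\le\eps_0/2$ such that $e^{Y|D|^p}f^\eps(T)\in L^2$ for all $\eps\in[0,\eps_1]$ and all $Y$. A bounded Lipschitz function $F$ on $\R^3$ satisfies $|F(\xi)|^5\le C\int_{|\zeta-\xi|\le1}|F(\zeta)|^2\dd\zeta$. Hence $F_\xi(\eps)=(Mh^\eps(T))^\wedge(\xi)$ satisfies
\[
\sup_\xi e^{Y|\xi|^p}|F_\xi(\eps)|<\infty\qquad\text{for all }\eps\in[0,\eps_1]\text{ and all }Y .
\]
Fix $Y$. The closed sets on which this supremum is at most $n$ increase to $[0,\eps_1]$. So one of them, say $S$, has measure at least $\eps_1/2$, and therefore logarithmic capacity at least $\eps_1/8$.

The functions $F_\xi$ are holomorphic and uniformly bounded in $|\eps|<\eps_0$. The two-constants theorem \cite{Ran} and Cauchy's estimate give
\[
|F_\xi'(0)|\le C\big(\sup_S|F_\xi|\big)^\vartheta\le Cn^\vartheta e^{-\vartheta Y|\xi|^p},
\]
where $\vartheta>0$ depends only on $\eps_0$ and $\eps_1$. As $Y$ is arbitrary, \eqref{eq:lin} holds for this $h_0$ with some constant. Every element of $\cH$ is a linear combination of four non-negative ones. The uniform boundedness principle then gives \eqref{eq:lin} as stated.
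\end{proof}

It remains to show that \eqref{eq:lin} is false. We will use the following bound twice. If $\|h\|\le1$, then $\varphi(z)=\int e^{-izv_1}Mh\dd v$ is entire, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:entire}
|\varphi(s+i\tau)|\le e^{\tau^2}.
\end{equation}

\subsection{Part I: wave packets}

\begin{proof}[Proof of Theorem \ref{thm:III} when $\gamma\le0$ or $\nu\le\frac12$]
For large $k$, let $\tau=k^{p/2}$ if $\gamma\le0$ and $\tau=1$ if $\gamma>0$. In both cases $1\le\tau\le k$, $\tau^2\le k^p$ and $\tau^\gamma k^{2\nu}=k^p$. Put $\chi=e^{(\tau+ik)v_1}$.

We first bound $\cD(\chi)$. By the symmetry between pre- and post-collisional velocities, we may restrict the integral to $v_1'\le v_1$ at the cost of a factor $2$. There $|\chi'-\chi|\le2|\chi|\min\{1,k|v_1'-v_1|\}$. With $u=v-v_*$ we have $|v_1'-v_1|\le\theta|u_\perp|+\theta^2|u|$. Also $M|\chi|^2=\|\chi\|^2M(\cdot-2\tau e)$. Integrating over $\sigma$, we find
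\[
\frac{\cD(\chi)}{\|\chi\|^2}\le C\iint M(v-2\tau e)M(v_*)|u|^\gamma\big((k|u_\perp|)^{2\nu}+(k|u|)^\nu\big)\dd v\dd v_*\le C\tau^\gamma k^{2\nu}=Ck^p .
\]
Since $\|\chi\|\ge1$, \eqref{eq:GS1} and Jensen's inequality for the spectral measure of $\chi$ give
\begin{equation}\label{eq:jensen}
\|e^{-T\cL}\chi\|\ge e^{-CTk^p}.
\end{equation}

Now assume \eqref{eq:lin}. Let $\|h_0\|=1$, and let $\varphi$ be the function in \eqref{eq:entire} for $h=e^{-T\cL}h_0$. The function $\varphi(z)e^{-(z-k)^2}$ is bounded by $C_Ye^{-Y(k/2)^p}$ on the real axis, and by $e^{8\tau^2}$ in the strip $0\le\im z\le2\tau$. The three lines theorem gives
\[
|\jp{h_0,e^{-T\cL}\chi}|=|\varphi(k+i\tau)|\le C_Y\exp\big(-\tfrac12Y(k/2)^p+3k^p\big).
\]
Take the supremum over $h_0$. For large $Y$ and $k\to\infty$, this contradicts \eqref{eq:jensen}.
\end{proof}

\subsection{Part II: radial eigenfunctions}
From now on $0<\gamma\le1$ and $\frac12<\nu<1$, so that $p=1$. If \eqref{eq:lin} held, then $\widehat{Mh}$ would decay faster than every exponential for each eigenfunction $h$ of $\cL$. The remaining case of Theorem \ref{thm:III} therefore follows from the next result.

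\begin{proposition}\label{prop:eig}
There are $y>0$ and a radial eigenfunction $h$ of $\cL$ such that $e^{(y+1)|\xi|}\widehat{Mh}(\xi)$ is unbounded.
\end{proposition}

At high frequency $r$, the operator $\cL$ acts on radial profiles like $r^{2\nu}$ times a convolution. Its symbol is the entire function
\begin{equation}\label{eq:A}
A(z)=c_\kappa\int_{\R^3}M(w+ze)\,|w|^\gamma|w_\perp|^{2\nu}\dd w,
\end{equation}
with the constant $c_\kappa>0$ fixed in \eqref{eq:Pi} below. An exponential weight moves the symbol to a line parallel to the real axis. We choose a line on which $A$ is too large to balance the eigenvalue. The following lemma is proved in Appendix \ref{app:B}; it fails for $\gamma=0$, where $A$ is constant.

\begin{lemma}\label{lem:kummer}
There are $c>0$ and arbitrarily large $y$ such that $|A(x-iy)|\ge c|x-iy|^\gamma$ for all $x\in\R$.
\end{lemma}

We first select the eigenfunctions. For radial $h$ we have $\widehat{Mh}(\xi)=\varphi(|\xi|)$, with $\varphi$ as in \eqref{eq:entire}.

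\begin{lemma}\label{lem:select}
There is $C_0$ such that, for every large $R$, $\cL$ has a radial eigenfunction $h$ with $\|h\|=1$, eigenvalue $\lambda\le2C_0R^{2\nu}$, and $|\varphi(R)|\ge e^{-R}$.
\end{lemma}

\begin{proof}
By \eqref{eq:GS2}, $\cL$ has compact resolvent, and it commutes with rotations. For radial $h$ we have $\varphi(R)=\jp{j_R,h}$, where $j_R=\sin(R|v|)/(R|v|)$. Here $\|j_R\|\asymp R^{-1}$ and $|\nabla j_R|\le C/|v|$. Interpolation and \eqref{eq:GS2} give $\jp{\cL j_R,j_R}\le C_0R^{2\nu}\|j_R\|^2$. So at least half of $\|j_R\|^2$ is carried by radial eigenfunctions with $\lambda\le2C_0R^{2\nu}$.

If $h$ lies in their span, then $g=\sqrt Mh$ satisfies $\|g\|_{H^\nu}+\|\jp v^\nu g\|_{L^2}\le CR^\nu\|g\|_{L^2}$. For large $C'$, the operator $P=\mathbf 1_{|D|\le C'R}\mathbf 1_{|v|\le C'R}$ therefore satisfies $\|Pg\|_{L^2}\ge\frac12\|g\|_{L^2}$. So the span has dimension at most $4\|P\|_{\mathrm{HS}}^2\le CR^6$. One element of an orthonormal eigenbasis must then have $|\varphi(R)|\ge cR^{-4}$.
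\end{proof}

Put $\mu_0=8C_0$. By Lemma \ref{lem:kummer} we can fix $y\ge2$ with
\begin{equation}\label{eq:ell}
|A(x-iy)|\ge\max\{4\mu_0,\,c\jp x^\gamma\}\qquad(x\in\R).
\end{equation}
Take $R$ large and $h$ from Lemma \ref{lem:select}. Suppose, for a contradiction, that $e^{(y+1)|s|}\varphi(s)$ is bounded on $\R$. \emph{The constants below may depend on $y$ and on the kernel, but not on $R$ or $h$.}

\subsubsection*{Normalisation}
Let $m=\max_{s\in\R}e^{ys}|\varphi(s)|$, attained at $s=r_0$. Then $e^{yr_0}\ge m\ge e^{(y-1)R}$, so that $m\ge1$ and $r_0\ge R/2$. Define
\[
u(s)=m^{-1}e^{ys}\varphi(s),\qquad\mu=\lambda r_0^{-2\nu}\in[0,\mu_0],\qquad N=\sqrt{r_0}.
\]
All derivatives of $\varphi$ are bounded, so interpolation shows that $u\in\cS(\R)$. We have $|u|\le1=|u(r_0)|$, and we claim that
\begin{equation}\label{eq:der}
|u^{(j)}(s)|\le C_j\jp s^{j/2}\qquad(s\in\R,\ j\ge0).
\end{equation}
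Indeed, fix $s$ and put $L=\jp s^{1/2}$. The function $u(z)e^{-(z-s)^2}$ is bounded by $1$ on $\R$. By \eqref{eq:entire} it is bounded by $e^{CL^2}$ for $|\im z|\le L$. The three lines theorem then bounds it by $e^{CL|\im z|}$ in that strip. So $|u|\le C$ on the disc of radius $1/L$ about $s$, and Cauchy's estimates give \eqref{eq:der}.

\subsubsection*{The model operator}
Write $\sigma=\cos\theta\,e+\sin\theta\,\omega$ with $\omega\perp e$, and put
\[
\Pi_r(w)=r^{-2\nu}\int b\,\big(1-\cos(\tfrac r2\sin\theta\;\omega\cdot w)\big)\dd\sigma .
\]
The substitution $t=\frac r2\sin\theta$, together with \eqref{eq:sing} and dominated convergence, shows that for some $c_\kappa>0$
\begin{equation}\label{eq:Pi}
\sup_w\,\jp w^{-2}\big|\Pi_r(w)-c_\kappa|w_\perp|^{2\nu}\big|\to0\qquad(r\to\infty).
\end{equation}
Let $\mathcal A$ be the operator that multiplies $s\mapsto e^{-ixs}$ by
\[
a(x)=\int M(w-iye)\,|xe-w|^\gamma\,\Pi_{r_0}(w)\dd w .
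\]
We have $|a^{(j)}(x)|\le C_j\jp x^{\gamma-j}$. To see this, split the integral smoothly. Where $|w|\le|x|/2$ and $|x|\ge1$, differentiate $|xe-w|^\gamma$. Elsewhere, move the derivatives onto the Gaussian and the cutoff, which is possible because $\Pi_{r_0}$ does not depend on $w_1$.

By \eqref{eq:Pi}, $\jp x^{-\gamma}|a(x)-A(x-iy)|\to0$ uniformly as $R\to\infty$. So \eqref{eq:ell} gives $|a(x)-\mu|\ge c\jp x^\gamma$ for large $R$. Thus $(a-\mu)^{-1}$ is a symbol of order $-\gamma$, with bounds uniform in $R$. By the standard kernel estimates, $(\mathcal A-\mu)^{-1}$ is convolution with a function $E$ satisfying, for every $n$,
\begin{equation}\label{eq:E}
|E(s)|+|s|\,|E'(s)|\le C_n|s|^{3\gamma/4-1}\jp s^{-n}\qquad(s\ne0).
\end{equation}
Put $U=(\mathcal A-\mu)u$, so that $u=E*U$. The symbol $(a-\mu)/(1+x^2)$ has order at most $-1$, so its kernel also satisfies \eqref{eq:E}. Applying it to $u-u''$ and using \eqref{eq:der}, we get
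\begin{equation}\label{eq:U}
|U(s)|\le C\jp s\qquad(s\in\R).
\end{equation}
The eigenvalue equation makes $U$ much smaller than this near $r_0$. Let $I_l=\{s:|s-r_0|\le l\sqrt N\}$.

\begin{lemma}\label{lem:local}
Let $1\le l\le8$ and $N^{-1/2}\le\delta\le1$. Suppose that $|u^{(j)}|\le C\delta N^j$ on $I_{2l}$ for $1\le j\le5$. Then $|U|\le C'\delta$ on $I_l$.
\end{lemma}

\begin{proof}
\emph{Step 1: the equation in Fourier space.} For $g,k\in L^1_3$, Bobylev's exchange of angular variables (see the appendix of \cite{ADVW}) gives
\[
\widehat{Q(g,k)}(\xi)=\int b\iint|v-w|^\gamma g(w)k(v)\,e^{-i\xi\cdot v}\big(e^{i\xi^-\cdot(v-w)}-1\big)\dd v\dd w\dd\sigma .
\]
The inner integral is the difference of the values of $(-\Delta_\zeta)^{\gamma/2}[\hat g(\zeta)\hat k(\xi-\zeta)]$ at $\zeta=\xi^-$ and at $\zeta=0$.

Fix $r\in I_l$ and $\xi=re$, so that $r\asymp N^2$. Set
\[
G(\zeta)=m^{-1}e^{yr}\hat M(\zeta)\varphi(|\xi-\zeta|),\qquad G_0(\zeta)=\hat M(\zeta)e^{y\zeta_1}u(r-\zeta_1),
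\]
and let $K=(-\Delta)^{\gamma/2}G$ and $K_0=(-\Delta)^{\gamma/2}G_0$. The equation $Q(M,Mh)+Q(Mh,M)=-\lambda Mh$ becomes
\begin{equation}\label{eq:eigF}
-\lambda u(r)=\int b\,[K(\xi^-)-K(0)]\dd\sigma+\int b\,[K(\xi^+)-K(\xi)]\dd\sigma .
\end{equation}
Since $\hat M(\zeta)e^{y\zeta_1}$ is the Fourier transform of $M(\cdot-iye)$, writing $u$ as a Fourier integral gives
\begin{equation}\label{eq:model}
\int b\,\big[K_0(-\tfrac{r_0}2\sin\theta\;\omega)-K_0(0)\big]\dd\sigma=-r_0^{2\nu}\mathcal Au(r).
\end{equation}
We shall show that the right-hand side of \eqref{eq:eigF} and the left-hand side of \eqref{eq:model} differ by $O(\delta r^{2\nu})$. Division by $r_0^{2\nu}$ then proves the lemma.

\emph{Step 2: bounds on derivatives.} Let $\partial=\partial_1^j\partial_\perp^\alpha$, and put $\delta_0=1$ and $\delta_j=\delta$ for $j\ge1$. We claim that, for $j+|\alpha|\le4$,
\begin{equation}\label{eq:Gb}
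|\partial G|+|\partial G_0|\le C\delta_jN^j\jp\zeta^{-4},\qquad|\partial(G-G_0)|\le C\delta N^{j-1}\jp\zeta^{-4}.
\end{equation}
Let first $|\zeta|\le l\sqrt N$, and put $q(\zeta)=|\xi-\zeta|-r+\zeta_1$. The function $q$ and its derivatives are $O(\jp\zeta^2N^{-2})$. Moreover,
\[
G-G_0=\hat M(\zeta)e^{y\zeta_1}\,q\int_0^1e^{-ytq}(u'-yu)(r-\zeta_1+tq)\dd t,
\]
and the argument of $u$ stays in $I_{2l}$. Each $\partial_1$ costs at most a factor $N$. Each $\partial_\perp$ that falls on $u$ comes with a derivative of $q$, and so costs only a power of $\jp\zeta$. The Gaussian absorbs these powers, and \eqref{eq:Gb} follows in this region.

For $|\zeta|\ge l\sqrt N$, all the derivatives in question are at most $CN^Ce^{-|\zeta|^2/4}$, which is more than enough. For $G_0$, and for $G$ when $|\zeta|\le r/2$, this follows from \eqref{eq:der}. For $G$ when $|\zeta|\ge r/2$, it follows from $m\ge1$, from $e^{yr}\le e^{2y|\zeta|}$, and from the boundedness of the derivatives of $\widehat{Mh}$.

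Next use the formula
\[
(-\Delta)^{\gamma/2}F(\zeta)=c\int\big(2F(\zeta)-F(\zeta+\zeta')-F(\zeta-\zeta')\big)|\zeta'|^{-3-\gamma}\dd\zeta',
\]
split at $|\zeta'|=1/N$ and at $|\zeta'|=1$. It shows that $|F|+N^{-2}|\nabla^2F|\le\jp\zeta^{-4}$ implies $|(-\Delta)^{\gamma/2}F|\le CN^\gamma\jp\zeta^{-3}$. As $\gamma\le1$, we obtain, for $j+|\alpha|\le2$,
\begin{equation}\label{eq:Kb}
|\partial K|+|\partial K_0|\le C\delta_jN^{j+1}\jp\zeta^{-3},\qquad|\partial(K-K_0)|\le C\delta N^j\jp\zeta^{-3}.
\end{equation}

\emph{Step 3: the errors.} Recall that $\xi^-=r\sin^2\frac\theta2\,e-\frac r2\sin\theta\,\omega$. We pass from \eqref{eq:eigF} to \eqref{eq:model} in four steps, each time using \eqref{eq:Kb}.
\begin{enumerate}[label=(\alph*)]
\item Drop the second integral in \eqref{eq:eigF}. The segment from $\xi$ to $\xi^+$ lies in $|\zeta|\ge r/2$. By Taylor's formula, the azimuthal mean of $K(\xi^+)-K(\xi)$ is at most $C\theta^2r^{-3}(rN^2+r^2N^3)\le C\theta^2N$. The error is thus $O(N)$, which is $O(\delta r^{2\nu})$ because $\nu>\frac12$.
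\item Replace $\xi^-$ by $\xi^-_\perp$. The error is at most
\[
C\int_0^{\pi/2}\theta^{-1-2\nu}\,r\theta^2\,\delta N^2\jp{r\theta}^{-3}\dd\theta\le C\delta N^2r^{2\nu-1}\le C\delta r^{2\nu}.
\]
\item Replace $K$ by $K_0$. After averaging over $\omega$, the error is at most
\[
C\delta\int_0^{\pi/2}\theta^{-1-2\nu}\min\{1,r^2\theta^2\}\dd\theta\le C\delta r^{2\nu}.
\]
\item Replace $r$ by $r_0$ in $\xi^-_\perp$. The mean of $K_0(t\omega)$ over $\omega$ has $t$-derivative $O(Nt\jp t^{-3})$. So the error is at most
\[
CN\,\frac{|r-r_0|}r\int_0^{\pi/2}\theta^{-1-2\nu}\min\{1,r^2\theta^2\}\dd\theta\le CN^{-1/2}r^{2\nu}\le C\delta r^{2\nu}.\qedhere
\]
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eig}]
By \eqref{eq:der}, Lemma \ref{lem:local} applies with $l=8$ and $\delta=1$. Hence $|U|\le C$ on $I_8$. From $u=E*U$, \eqref{eq:E} and \eqref{eq:U} we deduce that $u$ is bounded in the H\"older space $C^{\gamma/2}(I_4)$, uniformly in $R$.

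Now interpolate with \eqref{eq:der}. For $1\le j\le5<J$ and $0<t\le1$, we have on $I_2$
\[
|u^{(j)}|\le C_J\big(t^{\gamma/2-j}+t^{J-j}N^J\big).
\]
Taking $t=N^{-1-\gamma/20}$ and $J$ large gives $|u^{(j)}|\le CN^{j-\gamma/4}$ on $I_2$.

A second application of Lemma \ref{lem:local}, with $l=1$ and $\delta=N^{-\gamma/4}$, gives $|U|\le CN^{-\gamma/4}$ on $I_1$. Using \eqref{eq:E} and \eqref{eq:U} once more, we conclude that
\[
1=|u(r_0)|=|E*U(r_0)|\le CN^{-\gamma/4}.
\]
Since $N^2\ge R/2$, this is false for large $R$. Proposition \ref{prop:eig} is proved, and with it Theorem \ref{thm:III}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:family}}\label{app:A}

Let $\mathcal Y=C([0,T];\cH)\cap L^2(0,T;\cV)$. By \eqref{eq:GS1}, the solution of $\partial_th+\cL h=F$ satisfies
\[
\|h\|_{\mathcal Y}\le C_T\big(\|h(0)\|+\|F\|_{L^2(0,T;\cV^*)}\big),
\]
and $\|\Gamma(a,h)\|_{L^2(0,T;\cV^*)}\le C\|a\|_{\mathcal Y}\|h\|_{\mathcal Y}$. The Picard iterates therefore converge uniformly for small $|\eps|$. They are polynomials in $\eps$, so the limit is holomorphic, and it equals $\eps e^{-t\cL}h_0+O(|\eps|^2)$.

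Now let $h_0\ge0$ and $\eps\ge0$, and put $\rho=1+h^\eps$. Then $\rho$ is real and $\partial_t\rho=\Gamma(\rho,\rho)$. Testing with $C_c^\infty$ functions and with $1$, $v$ and $|v|^2$ gives the weak form of \eqref{eq:B} and the conservation laws. The bound in $\cH$ controls all moments and the $L\log L$ norm of $M\rho$. It remains to check positivity and the entropy inequality.

By the form of $\cD$ and dominated convergence, composition with a Lipschitz function maps $\cV$ continuously into itself. Mollifying in time, we obtain the chain rule
\[
\frac{\mathrm d}{\mathrm dt}\int\Psi(\rho)M\dd v=\jp{\partial_t\rho,\Psi'(\rho)}
\]
whenever $\Psi'$ is Lipschitz. For real $k\in\cV$ and $0\le a\in\cH$ we also have
\begin{equation}\label{eq:signs}
\jp{\Gamma(a,k_+),k_-}\ge0,\qquad\jp{\Gamma(k_++\delta,k_++\delta),\log(k_++\delta)}\le0\quad(\delta>0).
\end{equation}
Indeed, let $k\in C_c^\infty$, and replace the functions $x\mapsto x_\pm$ by smooth non-negative $1$-Lipschitz approximations with the same supports. Then the first inequality holds because the loss term vanishes, and the second is Boltzmann's $H$ theorem. Both pass to the limit by \eqref{eq:GS1}.

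\emph{Positivity.} Let $n=\rho_-$. By \eqref{eq:signs}, \eqref{eq:GS1} and $|\rho_+-1|\le|h^\eps|$,
\begin{align*}
\frac12\frac{\mathrm d}{\mathrm dt}\|n\|^2&\le\jp{\Gamma(\rho_+,n),n}+\jp{\Gamma(n,\rho),n}\\
&\le-\cD(n)+C\|h^\eps\|\,\|n\|_\cV^2+C\|n\|\,\|\rho\|_\cV\|n\|_\cV\le C\big(1+\|\rho\|_\cV^2\big)\|n\|^2,
\end{align*}
provided $\eps_0$ is small. Since $n(0)=0$, Gronwall's inequality gives $n=0$.

\emph{Entropy.} We have $\Gamma(\rho,\rho)=\Gamma(\rho+\delta,\rho+\delta)+\delta\cL\rho$. By \eqref{eq:signs} and the conservation of mass,
\[
\frac{\mathrm d}{\mathrm dt}\int(\rho+\delta)\log(\rho+\delta)M\dd v\le\jp{\cL\rho,\,\delta\log(1+\rho/\delta)} .
\]
On $[0,\infty)$, the functions $x\mapsto\delta\log(1+x/\delta)$ are $1$-Lipschitz and tend to zero pointwise as $\delta\to0$. So $\delta\log(1+\rho/\delta)\to0$ in $L^2(0,T;\cV)$, and $\int\rho\log\rho\,M\dd v$ is non-increasing. Since mass and energy are conserved, $\int f^\eps\log f^\eps\dd v$ is non-increasing too.\qed

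\section{Proof of Lemma \ref{lem:kummer}}\label{app:B}

Put $n=3+2\nu$. In \eqref{eq:A}, write $M(w+ze)=M(w)e^{-z^2/2}e^{-zw_1}$, expand the last factor, and integrate in polar coordinates. This identifies $A$ with a Kummer function:
\[
A(z)=A(0)\,e^{-z^2/2}\,{}_1F_1\Big(\frac{n+\gamma}2;\frac n2;\frac{z^2}2\Big).
\]
As $A$ is even and real on $\R$, it suffices to consider $z=x+iy$ with $x\ge0$ and $y>0$. The large-argument expansion \cite[13.7.2]{DLMF} gives, uniformly in this quadrant,
\begin{equation}\label{eq:asym}
A(z)=c_1z^\gamma\Big(1+O(|z|^{-2})+e^{\Theta(z)}\big(1+O(|z|^{-2})\big)\Big),\qquad\Theta(z)=-\frac{z^2}2-(n+2\gamma)\log z+c_2 .
\end{equation}
Here $c_1>0$ and $c_2\in\mathbb C$. The exponential term is present because $-\gamma/2$ is not a pole of the Gamma function.

For large $y$, $\re\Theta(x+iy)$ is positive at $x=0$, and its $x$-derivative is at most $-x$. So it has a unique zero $x_0(y)$, which depends continuously on $y$ and satisfies $x_0(y)\sim y$. At this zero, $\im\Theta=-x_0y+O(1)\to-\infty$. Hence there are arbitrarily large $y$ for which $\Theta(x_0+iy)\in2\pi i\mathbb Z$.

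Fix such a $y$. If $|x-x_0|\le1/(2y)$, then $|\Theta(x+iy)-\Theta(x_0+iy)|\le1$, and so $\re e^\Theta>0$. For all other $x\ge0$ we have $|\re\Theta|\ge\frac13$. In both cases $|1+e^\Theta|\ge c(1+|e^\Theta|)$ with an absolute constant $c>0$. The lemma now follows from \eqref{eq:asym}.\qed

\end{document}
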